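\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{motivation}[theorem]{Motivation}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\renewcommand{\P}{\mathbf P}
\renewcommand{\O}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\perf}{\mathrm{perf}}
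\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}

\title{The second cohomology of separably rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective separably rationally connected variety in characteristic $p>0$. We prove that $H^2(X,\O_X)=0$, with no restriction on $p$ or on the dimension. We also prove that $H^2(X,\mu_p)$ is detected by rational curves. The latter is the case $\ell=p$ of the cohomological form of Voisin's integral Tate conjecture for one-cycles, which Tian and Xu recently proved for $\ell\ne p$. Both proofs compare curves of different $p$-ranks mapping to $X$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the $p$-primary part of the second cohomology of a separably rationally connected variety in terms of its rational curves. Let $k$ be an algebraically closed field. Recall that a smooth connected projective $k$-variety $X$ is \emph{separably rationally connected} if it has a \emph{very free} curve, that is, a map $f\colon\P^1\to X$ with $f^*T_X$ ample. Such a variety has no nonzero differential forms of positive degree. In characteristic zero, Hodge symmetry then gives $H^i(X,\O_X)=0$ for all $i>0$. In characteristic $p$ Hodge symmetry fails, and it has been an open problem whether this vanishing survives.

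\begin{example}
The group $H^1(X,\O_X)$ vanishes by work of Biswas--dos Santos and Gounelas \cite{BdS,Gou}, and the top group vanishes by Serre duality. Gounelas points out how little is known in between. In dimension three, Nygaard proved the vanishing for separably unirational varieties \cite{Nyg}, and Shepherd-Barron for Fano varieties \cite{SB}. In any dimension, Esnault proved that $H^i(X,W\O_X)$ is torsion for $i>0$ \cite{Esn}, but this torsion can contribute to $H^i(X,\O_X)$.
\end{example}

\begin{example}
Voisin conjectured that the integral $\ell$-adic homology of $X$ in degree two is generated by curves, and deduced this over the complex numbers from the Tate conjecture for surfaces \cite{Voi}. Tian and Xu have proved the conjecture for every prime $\ell$ invertible in $k$ \cite[Theorem 1.6]{TX}. They prove it in the dual form: a class in $H^2(X,\mu_\ell)$ which vanishes on every rational curve is zero.
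\end{example}

In degree two these are instances of one question, about the flat cohomology $H^2(X,G)$ of a finite commutative group scheme $G$. The simple group schemes not covered by \cite{TX} are $\alpha_p$, $\Z/p$ and $\mu_p$, and the first two together control $H^2(X,\O_X)$. We will treat all three.

\begin{motivation}
The obstruction to deforming a line bundle lies in $H^2(X,\O_X)$. Without control of this group, one does not know that a deformation of $X$ is projective, or that it has the same Picard group. Gounelas and Javanpeykar showed that the specialization map on Picard groups has finite cokernel of $p$-power order \cite{GJ}. We will see that this cokernel is zero.
\end{motivation}

\subsection{Coherent cohomology}
From now on $k$ has characteristic $p>0$, and $X$ is a smooth projective separably rationally connected $k$-variety of dimension $n\ge1$.

\begin{theorem}\label{thm:coherent}
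We have $H^2(X,\O_X)=0$.
\end{theorem}

\begin{corollary}\label{cor:pic}
Let $R$ be a complete noetherian local ring with residue field $k$. Every formal deformation of $X$ over $R$ comes from a smooth projective $R$-scheme $\mathcal X$, and $\Pic(\mathcal X)\to\Pic(X)$ is bijective. If $R$ is a discrete valuation ring with fraction field $K$, the specialization map $\Pic(\mathcal X_{\overline K})\to\Pic(X)$ is bijective.
\end{corollary}

\begin{corollary}\label{cor:low}
If $n\le3$, then $H^i(X,\O_X)=0$ for all $i>0$. If $n=4$, then $H^i(X,\Z/p)=0$ for all $i>0$; if $X$ is moreover Frobenius split or ordinary, then $H^i(X,\O_X)=0$ for all $i>0$.
\end{corollary}

\begin{warning}
The word ``separably'' is essential. There are unirational K3 surfaces \cite{Shi}. Waldron and Witaszek have also constructed a smooth Fano fourfold $Y$ with $H^1(Y,\O_Y)\ne0$ \cite{WW}, so that $Y\times Y$ is a Fano variety with $H^2(\O)\neq0$.
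\end{warning}

\begin{remark}
We do not settle the vanishing of $H^i(X,\O_X)$ for $3\le i\le n-1$ in general. Remark \ref{rmk:higher} says where the restriction on the degree enters.
\end{remark}

\subsection{Flat cohomology and one-cycles}

\begin{theorem}\label{thm:flat}
For every finite commutative $k$-group scheme $G$ of $p$-power order, the restriction map
\[ H^2(X,G)\longrightarrow\prod_{f\colon\P^1\to X}H^2(\P^1,G) \]
is injective. In particular, $H^2(X,\alpha_p)=H^2(X,\Z/p)=0$.
\end{theorem}

Together with \cite[Theorem 1.6]{TX}, this gives the same statement for all finite commutative $G$. We translate the case $G=\mu_{p^r}$ into a statement about cycle classes in Remark \ref{rmk:milne}.

\subsection{Curves of varying $p$-rank}
Very free curves allow us to map any curve to $X$, and then to deform the source. In characteristic $p$ the cohomology of the source changes as it deforms, and each of the three group schemes is handled by a different choice of source.
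\begin{itemize}
\item For $\alpha_p$ we use a supersingular elliptic curve $E$. A gerbe gives a function on the space of maps $E\to X$. This function is constant, and its derivative recovers the gerbe.
\item For $\Z/p$ we deform a polygon of rational curves to a supersingular elliptic curve, where the gerbe has a unique trivialization.
\item For $\mu_p$ we test on a surface $B\times E$ with $E$ ordinary. We then exchange the roles of the two factors, and deform $B$ to a union of rational curves.
\end{itemize}

Several ingredients are borrowed. Treating separately the parts of $H^i(X,\O_X)$ on which Frobenius is nilpotent and bijective is the approach of \cite{Nyg,Gou}. Descending a trivialization along a family of very free curves is in the spirit of \cite{BdS}. The reduction to polygons in \S\ref{sub:descent}, and the idea of moving a polygon in a family of genus one curves, are those of \cite{TX}; there the family joins two cusps of a modular curve, whereas ours joins a cusp to a supersingular point. The combs of \S\ref{sub:combs} come from \cite{GHS}, and their Galois-invariant form from \cite{Kol04}.

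\subsection{Overview}
We collect notation and standard facts in \S\ref{sec:notation}. We treat $\alpha_p$ in \S\ref{sec:alpha}, $\Z/p$ in \S\ref{sec:etale}, and $\mu_p$ in \S\ref{sec:mu}. The results stated above are deduced in \S\ref{sec:consequences}. Theorem \ref{thm:coherent} does not use \S\ref{sec:mu}.

\section{Notation}\label{sec:notation}

Cohomology with coefficients in a finite group scheme is fppf cohomology. We identify $H^2(X,G)$ with the group of $G$-gerbes, so that a class vanishes exactly when its gerbe has a global object. We write $F$ for the absolute Frobenius and $Z_\perf$ for the perfection of a scheme $Z$. A \emph{family of nodal curves} is flat, projective and finitely presented, with connected nodal geometric fibres.

\begin{notation}[Differential forms]\label{not:forms}
On a smooth $k$-variety $Y$, let $B^j\subset Z^j\subset\Omega^j$ be the sheaves of exact and closed forms, and let $C$ be the Cartier operator. There are exact sequences
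\[ 0\to\O\xrightarrow{F}\O\xrightarrow{d}B^1\to0,\qquad
0\to B^1\to Z^1\xrightarrow{C}\Omega^1\to0,\qquad
0\to\Omega^1_{\log}\to Z^1\xrightarrow{1-C}\Omega^1\to0, \]
the last in the \'etale topology, where $\dlog$ identifies $\O^\times/p$ with $\Omega^1_{\log}$ \cite[Chapter 0, \S2]{Ill}. We have
\[ H^2(Y,\alpha_p)=H^1(Y,B^1),\qquad H^2(Y,\mu_p)=H^1_{\text{\'et}}(Y,\Omega^1_{\log}). \]
For $Y=X$ we have $H^0(X,\Omega^j)=0$ for $j>0$ \cite[IV.3.8]{Kol96}. Since $\Omega^1/Z^1=B^2\subset\Omega^2$, the sheaves $\Omega^1/B^1$ and $\Omega^1/\Omega^1_{\log}$ have no nonzero global sections. Hence both maps
\begin{equation}\label{eq:inject}
H^2(X,\alpha_p)\to H^1(X,\Omega^1),\qquad \dlog\colon H^2(X,\mu_p)\to H^1(X,\Omega^1)
\end{equation}
are injective.
\end{notation}

\begin{notation}[Very free curves]\label{not:free}
There is a very free curve through every point of $X$, and it may be taken to be an embedding if $n\ge3$ \cite[IV.3.9, II.3.14]{Kol96}.

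Let $\cC\to S$ be a family of nodal curves and $h\colon\cC_s\to X$ a map. If $H^1(h^*T_X)=0$, then the scheme $\Hom_S(\cC,X\times S)$ is smooth over $S$ at $h$. The same holds for the scheme of maps with a prescribed value along a section $z$ of the smooth locus, provided that $H^1(h^*T_X(-z))=0$ \cite[II.1.7]{Kol96}.

Fix $x_0\in X(k)$. By \cite[Proposition 3.2]{TX}, the scheme of very free maps $f$ with $f(0)=x_0$ has an irreducible component $M$ such that
\[ M\to X,\qquad f\mapsto f(\infty) \]
is smooth and surjective, with geometrically integral generic fibre. In particular, all fibre powers of $M$ over $X$ are connected.
\end{notation}

\begin{notation}[Stable maps]\label{not:stable}
Fix a polarization of $X$. Given a stable pointed curve over a noetherian $k$-algebra $R$, put
\[ \cM=\Mbar_{g,r}(X,d)\times_{\Mbar_{g,r}}\Spec R. \]
This is the stack of stable maps of degree $d$ whose source stabilizes to the given curve. It is proper over $R$ with finite diagonal \cite[\S2]{AO}. We write $\pi\colon\cC\to\cM$ and $h\colon\cC\to X$ for the universal curve and map. Any stack of finite type over $R$ with finite diagonal receives a finite surjection from a scheme \cite[Theorem 2.7]{EHKV}.
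\end{notation}

\begin{notation}[Brauer groups]\label{not:brauer}
We use the Kummer sequence
\[ 0\to\Pic(Y)/p\xrightarrow{c_1}H^2(Y,\mu_p)\to\Br(Y)[p]\to0, \]
and the following facts from \cite{CTS}. On a projective variety, every Brauer class comes from a Severi--Brauer scheme. A curve over an algebraically closed field, possibly singular, has trivial Brauer group. The Brauer group of a smooth variety injects into that of any dense open subset, and for smooth projective surfaces it is unchanged by blowing up points.
\end{notation}

\section{$\alpha_p$-gerbes}\label{sec:alpha}

In this section we prove that $H^2(X,\alpha_p)=0$. We give a vanishing criterion for classes in $H^1(X,\Omega^1)$ in \S\ref{sub:criterion}, and apply it to a supersingular elliptic curve in \S\ref{sub:ss}. The criterion will be used again in \S\ref{sec:mu}.

\subsection{Testing on curves}\label{sub:criterion}

\begin{lemma}\label{lem:rational}
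Let $\gamma\in H^1(X,\Omega^1_X)$. If $f^*\gamma=0$ in $H^1(\P^1,f^*\Omega^1_X)$ for every very free curve $f$, then $\gamma=0$.
\end{lemma}
\begin{proof}
Let $P\to X$ be the $\Omega^1_X$-torsor defined by $\gamma$. Let $V$ be the scheme of very free curves. It is smooth, and the evaluation map $e\colon V\times\P^1\to X$ is smooth and surjective.

On each fibre of $V\times\P^1\to V$, the bundle $e^*\Omega^1_X$ has no nonzero sections. Its direct image is therefore zero, and its first higher direct image is a vector bundle whose formation commutes with base change. The class $e^*\gamma$ is a section of this bundle which vanishes at every closed point. Thus $e^*\gamma=0$, and $e$ lifts to a map $s\colon V\times\P^1\to P$. It suffices to show that $s$ descends to $X$. The fibre square of $e$ is reduced, so we need only check that
\[ s(f_1,t_1)=s(f_2,t_2)\quad\text{for closed points with }f_1(t_1)=f_2(t_2). \]

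Glue the two curves at $t_1$ and $t_2$ to get a map $h_0\colon C_0\to X$. We have $H^1(h_0^*T_X)=0$ and $H^0(h_0^*\Omega^1_X)=0$. Realize $C_0$ as the closed fibre of the blowup $\cC$ of $\P^1_{k[[q]]}$ at a closed point. By the first vanishing, $h_0$ extends to $h\colon\cC\to X$. By the second, the generic fibre of $h$ is very free, and $H^1(\cC,h^*\Omega^1_X)$ has no $q$-torsion. The class $h^*\gamma$ vanishes on the generic fibre because $e^*\gamma=0$, so it vanishes. Hence $h_0$ lifts to $P$. Each $f_i$ has only one lift, namely $s(f_i,-)$, so these two lifts agree at the node.
\end{proof}

Let $E$ be an elliptic curve, $B^\circ$ a smooth connected affine curve, and $g\colon B^\circ\times E\to X$ a map. For $\gamma\in H^1(X,\Omega^1_X)$, write
\[ \gamma_g\in H^1(B^\circ\times E,\pr_1^*\Omega^1_{B^\circ})=H^0(B^\circ,\Omega^1)\otimes H^1(E,\O) \]
for the image of $g^*\gamma$ under $g^*\Omega^1_X\to\Omega^1_{B^\circ\times E}\to\pr_1^*\Omega^1_{B^\circ}$. We write $B$ for the smooth projective completion of $B^\circ$. After blowing up points outside $B^\circ\times E$, the map $g$ extends; we denote the result by
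\begin{equation}\label{eq:resolve}
B\times E\xleftarrow{\ \sigma\ }\Sigma\xrightarrow{\ \tilde g\ }X.
\end{equation}

\begin{proposition}\label{prop:criterion}
Fix an elliptic curve $E$ over $k$ and a class $\gamma\in H^1(X,\Omega^1_X)$. Suppose that $\gamma_g=0$ for every $g\colon B^\circ\times E\to X$ with $B$ of genus at least two. Then $\gamma=0$.
\end{proposition}
\begin{proof}
Every curve has a separable cover of genus at least two, so $\gamma_g=0$ with no condition on the genus.

Let $f$ be a very free curve. Choose $\varphi\colon E\to\P^1$ of degree prime to $p$, and put $h=f\varphi$. The bundle $h^*T_X$ is a sum of line bundles of positive degree, so $H^1(h^*T_X)=0$ and $\Hom(E,X)$ is smooth at $h$. Every nonzero $\xi\in H^0(h^*T_X)$ is therefore tangent to a smooth affine curve $B^\circ\subset\Hom(E,X)$. Evaluating $\gamma_g$ on this tangent vector gives
\[ \langle h^*\gamma,\xi\rangle=0\quad\text{in }H^1(E,\O). \]
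Since $\omega_E$ is trivial, Serre duality shows that $h^*\gamma=0$ in $H^1(E,h^*\Omega^1_X)$. Taking the trace along $\varphi$ gives $f^*\gamma=0$. Now apply Lemma \ref{lem:rational}.
\end{proof}

\subsection{Supersingular elliptic curves}\label{sub:ss}

\begin{theorem}\label{thm:alpha}
We have $H^2(X,\alpha_p)=H^1(X,B^1)=0$.
\end{theorem}
\begin{proof}
Let $\beta\in H^1(X,B^1)$, with image $\gamma\in H^1(X,\Omega^1)$. Choose $E$ supersingular. By \eqref{eq:inject} and Proposition \ref{prop:criterion}, it suffices to show that $\gamma_g=0$ for every $g$.

In \eqref{eq:resolve}, the map $\sigma^*$ is bijective on the cohomology of $\O$. By the first sequence of Notation \ref{not:forms} and the five lemma, it is bijective on the cohomology of $B^1$. Hence $g^*\beta$ extends to a class $\beta'\in H^1(B\times E,B^1)$.

Let $\rho\colon B\times E\to B$ be the projection. Since $R^2\rho_*\O=0$, we have an exact sequence of Zariski sheaves
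\[ \O_B\otimes H^1(E,\O)\xrightarrow{F}\O_B\otimes H^1(E,\O)\xrightarrow{d}R^1\rho_*B^1\to0. \]
The first map sends $a\otimes v$ to $a^p\otimes F(v)$. It is zero because $E$ is supersingular, so the second map is an isomorphism. The image of $\beta'$ in $H^0(B,R^1\rho_*B^1)$ is thus $du$ for a global section
\[ u\in H^0(B,\O)\otimes H^1(E,\O). \]
It follows that $\gamma_g=(d_B\otimes1)(u)|_{B^\circ}$. As $B$ is projective, $u$ is constant, and $\gamma_g=0$.
\end{proof}

\begin{remark}\label{rmk:higher}
For a class in $H^i(X,\alpha_p)$ and a proper family of maps $E\to X$ with base $B$, the same construction gives $u\in H^{i-2}(B,\O)\otimes H^1(E,\O)$. When $i>2$, properness no longer forces $du=0$.
\end{remark}

\section{$\Z/p$-gerbes}\label{sec:etale}

In this section we prove that $H^2(X,\Z/p)=0$. In \S\ref{sub:spread} we show that a trivialization which is unique over a special curve spreads to the generic curve. We use this in \S\ref{sub:polygon} to trivialize a gerbe on families of polygons, and descend to $X$ in \S\ref{sub:descent}.

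\subsection{Spreading unique sections}\label{sub:spread}

\begin{lemma}\label{lem:spread}
Let $R$ be a henselian noetherian local ring, and let $\cM$ be an algebraic stack, proper over $R$, with finite diagonal. Let $\cT$ be an \'etale sheaf of sets on the category of schemes over $\cM$. Suppose that for every scheme $Z$ finite over $\cM$, the stalks of $\cT|_{Z_{\text{\'et}}}$ along the closed fibre of $Z$ are singletons. Then $\cT(L)\ne\emptyset$ for every map $\Spec L\to\cM$ with $L$ a perfect field.
\end{lemma}
\begin{proof}
Such a $Z$ is proper over $R$. Restriction to the closed fibre is therefore bijective on sections of any \'etale sheaf of sets \cite[XII.5.1]{SGA4}, and $\cT(Z)$ is a singleton.

Take $Z\to\cM$ finite and surjective, and let $t$ be the element of $\cT(Z)$. The scheme $Z\times_\cM Z$ is also finite over $\cM$, so the two pullbacks of $t$ to it agree. The given $L$-point lifts to $Z$ over a finite Galois extension $L'/L$. The resulting element of $\cT(L')$ has equal pullbacks to $\cT(L'\otimes_LL')$, so it descends to $L$.
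\end{proof}

\subsection{Polygons}\label{sub:polygon}

Fix a $\Z/p$-gerbe $\cG$ on $X$ and an object $A_0$ of $\cG$ over $x_0$. Consider a family of nodal curves $\pi\colon\cC\to Z$, with a section $z$ and a map $h\colon\cC\to X$ sending $z$ to $x_0$. A \emph{based trivialization} is an object of $h^*\cG$ over $\cC$, together with an isomorphism between its restriction along $z$ and $A_0$.

Based trivializations have no nontrivial automorphisms, so they form an \'etale sheaf $\cT$ on $Z$. A proper curve over an algebraically closed field has $H^2(\Z/p)=0$, by the Artin--Schreier sequence. Hence $R^2\pi_*\Z/p=0$ by proper base change, and $\cT$ is a torsor under $R^1\pi_*\Z/p$.

\begin{example}\label{ex:tree}
If the fibres of $\pi$ are trees of rational curves, then $R^1\pi_*\Z/p=0$, and there is a unique based trivialization. Likewise, the stalk of $\cT$ is a singleton at any point whose fibre is a supersingular elliptic curve with rational trees attached.
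\end{example}

Choose a semistable, non-isotrivial elliptic fibration $\cE\to S$ over a smooth projective connected curve, with zero section $z$. Its $j$-invariant takes every value. So there is a supersingular fibre $\cE_s$, and a fibre $\cE_c$ which is a polygon. After a base change ramified at $c$, and passing to the minimal regular model, we may assume that $\cE_c$ has at least three sides.

\begin{proposition}\label{prop:polygon}
Let $Q$ be a connected $k$-variety, and let $h\colon Q\times\cE_c\to X$ send $Q\times z$ to $x_0$. Suppose that $H^1(h_q^*T_X(-z))=0$ for every $q\in Q$. Then $h$ has a based trivialization.
\end{proposition}
\begin{proof}
By Notation \ref{not:free}, $Q$ maps to the fibre $H_c$ of a connected open subscheme $H$ of the scheme of based maps from $\cE/S$ to $X$, where $H$ is smooth and of finite type over $S$. We will show that $\cT$ has a section over $H_c$.

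Let $K$ be an algebraic closure of $k(S)$, and let $R\subset K$ be a henselization of $\O_{S,s}$. Form the stack of Notation \ref{not:stable} for the pointed curve $\cE_R$, and let $\cM$ be the closed substack where the marked point maps to $x_0$. By Example \ref{ex:tree}, Lemma \ref{lem:spread} applies to $\cM$. It shows that $\cT$ has a section over the perfection of each generic point of $H_K$. Since $\cT$ is a torsor under an \'etale group, it has a section over the generic point itself. These finitely many sections are defined over a finite extension of $k(S)$. Let $S'$ be the normalization of $S$ in this extension, and put $H'=H\times_SS'$. Then $H'$ is smooth over $S'$, hence normal, and $\cT$ has a section over each of its generic points.

The sheaf $R^1\pi_*\Z/p$ is the kernel of $F-1$ on the line bundle $R^1\pi_*\O$. It is finite \'etale where the Hasse invariant is invertible, and this locus contains $c$. Over that locus $\cT$ is finite \'etale over $H'$, so the generic sections extend by normality. Finally, the fibre of $H'$ over any point of $S'$ above $c$ is $H_c$.
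\end{proof}

\subsection{Descent}\label{sub:descent}

\begin{theorem}\label{thm:etale}
We have $H^2(X,\Z/p)=0$.
\end{theorem}
\begin{proof}
Let $M\to X$ be as in Notation \ref{not:free}. By Example \ref{ex:tree}, the universal map $M\times\P^1\to X$ has a unique trivialization based at $0$. Its restriction along $\infty$ is an object $A$ of $\cG$ over $M$.

Put $Q=M\times_XM$. Choose two adjacent sides $C_1,C_2$ of $\cE_c$ which do not contain $z$. Give each a coordinate which is $\infty$ at their common node and $0$ at its other node. A point $(f_1,f_2)\in Q$ then defines a map $h\colon\cE_c\to X$, equal to $f_i$ on $C_i$ and constant with value $x_0$ on the remaining chain $D$. The bundle $h^*T_X(-z)$ has a filtration with graded pieces
\[ f_1^*T_X(-2),\qquad f_2^*T_X(-1),\qquad T_{X,x_0}\otimes\O_D(-z). \]
None of these has any $H^1$. By Proposition \ref{prop:polygon}, the family $Q\times\cE_c\to X$ has a based trivialization.

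By uniqueness on trees, this trivialization is $A_0$ on $Q\times D$, and on $Q\times C_i$ it is pulled back from $M\times\P^1$. Comparing the two sides at their common node gives an isomorphism
\[ \psi\colon\pr_1^*A\xrightarrow{\ \sim\ }\pr_2^*A\quad\text{over }Q. \]
The failure of the cocycle condition for $\psi$ is a section of $\Z/p$ over $M\times_XM\times_XM$. This scheme is connected, so the section is a constant $a$. Then $\psi-a$ satisfies the cocycle condition. Since $M\to X$ is smooth and surjective, $A$ descends to an object of $\cG$ over $X$.
\end{proof}

\section{$\mu_p$-gerbes}\label{sec:mu}

In this section we fix a class $\alpha\in H^2(X,\mu_p)$ which vanishes on every rational curve, and prove that $\alpha=0$. We describe its trivializations on families of curves in \S\ref{sub:roots}, and construct combs in \S\ref{sub:combs}. In \S\ref{sub:exchange} we deduce that $\alpha$ vanishes on constant curves over perfect fields, and apply Proposition \ref{prop:criterion}.

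Replacing $X$ by $X\times\P^2$, we assume that $n\ge3$. Put $\gamma=\dlog\alpha$. The degree of $\alpha$ on a rational curve, an element of $\Z/p$, equals the degree of $\gamma$ on it. The latter is a regular function on $\Hom(\P^1,X)$. Hence $\alpha$ also vanishes on rational curves defined over any algebraically closed extension of $k$.

\subsection{Trivializations over perfect bases}\label{sub:roots}

Given a family of nodal curves $\cC\to Z$ and a map $h\colon\cC\to X$, now let $\cT(Z)$ be the set of isomorphism classes of objects of the gerbe $h^*\alpha$ over $\cC\times_ZZ_\perf$. This scheme is reduced, so the objects have no nontrivial automorphisms, and $\cT$ is an \'etale sheaf. Its stalks are the sets $\cT(A)$, where $A$ is the perfection of a strict henselization of $Z$.

\begin{lemma}\label{lem:roots}
Let $Z=\Spec A$, with $A$ a perfect strictly henselian local $k$-algebra, and let $C_0$ be the closed fibre of $\cC$.
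\begin{enumerate}
\item If every component of $C_0$ is rational, then $\cT(A)$ is a singleton.
\item Suppose that $C_0$ is a smooth curve with rational trees attached, and that $A$ is a normal domain with fraction field $L$. If $\cT(L)\ne\emptyset$, then $\cT(A)\to\cT(L)$ is bijective.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that the Brauer class of $h^*\alpha$ vanishes. Represent it by a Severi--Brauer scheme over $\cC$. Over $C_0$ this is a projective bundle. A sufficiently negative line subbundle gives a section whose normal bundle has no $H^1$. The scheme of sections is smooth over $A$ at this point, so the section lifts to $\cC$.

Thus $h^*\alpha$ is the gerbe of $p$-th roots of a line bundle $\cL$. Every unit of $A$ is a $p$-th power, so
\[ \cT(A)=\{\mathcal N\in\Pic(\cC)\mid\mathcal N^{\otimes p}\cong\cL\}, \]
and similarly over $L$. Let $J=\Pic^0_{\cC/A}$, a semiabelian scheme \cite[\S9.4]{BLR}. If $I$ is the set of components of $C_0$, the multidegree gives an exact sequence
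\[ 0\to J(A)\to\Pic(\cC)\to\Z^I\to0, \]
since smooth points of $C_0$ lift to sections.

The degree of $\cL$ on each rational component is divisible by $p$. In case (2), so is the total degree, because $\cT(L)\ne\emptyset$. In both cases we may therefore change $\cL$ by a $p$-th power so that $\cL\in J(A)$. Then $\cT(A)$ is the set of $A$-points of $[p]^{-1}(\cL)\subset J$.

In case (1), write $[p]$ as the relative Frobenius $J\to J^{(p)}$ followed by the Verschiebung $J^{(p)}\to J$. The first map is bijective on $A$-points because $A$ is perfect. The second is an isomorphism on the closed fibre, which is a torus. It is therefore \'etale along that fibre, and bijective on $A$-points by Hensel's lemma.

In case (2), $J$ is an abelian scheme, so $[p]^{-1}(\cL)$ is finite over $A$. As $A$ is normal, its $A$-points and its $L$-points coincide.
\end{proof}

\subsection{Combs}\label{sub:combs}

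\begin{lemma}\label{lem:comb}
Let $L\supset k$ be a perfect field, $B$ a smooth connected projective $k$-curve, and $g\colon B_L\to X$ a map. There is a nodal curve $\Gamma\subset(B\times X)_L$ with $H^1(\Gamma,N_\Gamma)=0$ which is obtained from the graph of $g$ by attaching, over $\overline L$, disjoint smooth rational curves lying in fibres over $B$.
\end{lemma}
\begin{proof}
Let $T$ be the $L$-scheme of pairs $(b,f)$, where $b\in B$ and $f$ is a very free embedding with $f(0)=g(b)$. It is smooth and surjective over $B_L$. Given geometric points $(b_i,f_i)$ with distinct $b_i$, attach the curves $R_i=\{b_i\}\times f_i(\P^1)$ to the graph $\Gamma_0$.

We use the description of $N_\Gamma$ in \cite[Lemma 2.6]{GHS}. The bundle $N_\Gamma|_{R_i}$ contains the nef bundle $N_{R_i}$ as a subsheaf of full rank, so $H^1(N_\Gamma|_{R_i}(-1))=0$. Thus $H^1(N_\Gamma)=H^1(N_\Gamma|_{\Gamma_0})$. The bundle $N_\Gamma|_{\Gamma_0}$ is obtained from $g^*T_X$ by allowing a simple pole at each $b_i$ in the direction $df_i(0)$. By Serre duality, $H^1(N_\Gamma)$ is dual to
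\[ U=\{\eta\in H^0(g^*\Omega^1_X\otimes\omega_B)\mid\eta(b_i)\text{ annihilates }df_i(0)\text{ for all }i\}. \]

Start with no attached curves. It suffices to show that if $\Gamma$ is defined over $L$ and $U\ne0$, then attaching a further Galois orbit can make $U$ smaller. Since $H^1(f^*T_X(-2))=0$, the derivative $df(0)$ of a general very free embedding through a given point is a general tangent vector. So there is a nonempty affine open $T'\subset T$, defined over $L$, on which $b$ differs from the previous $b_i$ and $df(0)$ is not annihilated by all of $U$. We need a Galois orbit in $T'(\overline L)$ which maps injectively to $B(\overline L)$.

We may take $T'\subset\A^N_L$ of pure dimension $r$. Pairs of distinct points of $T'$ with the same image in $B$ form a family of dimension at most $2r-1$. Containing a given such pair imposes $2r$ conditions on an affine subspace of codimension $r$. A general such subspace therefore meets $T'$ and contains no such pair. Since $L$ is infinite, we can choose it to be defined over $L$. Any Galois orbit in the intersection will do.
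\end{proof}

\subsection{Exchanging the two curves}\label{sub:exchange}

\begin{proposition}\label{prop:constant}
Let $B$ be a smooth connected projective $k$-curve of genus at least two, $L\supset k$ a perfect field, and $g\colon B_L\to X$ a map. Then $g^*\alpha=0$ in $H^2(B_L,\mu_p)$.
\end{proposition}
\begin{proof}
The moduli stack of stable curves of a given genus is irreducible \cite{DM}. So there is a stable curve $\cB\to S$ over a smooth connected $k$-curve, with one fibre $\cB_o$ equal to $B$ and another fibre $\cB_s$ having only rational components.

Take $\Gamma\subset(\cB_o\times X)_L$ as in Lemma \ref{lem:comb}. It is a local complete intersection with $H^1(N_\Gamma)=0$, so the Hilbert scheme of $\cB\times X$ over $S$ is smooth over $S$ at $\Gamma$ \cite[I.2.15]{Kol96}. Choose a connected open neighbourhood $H$ of this point, smooth and of finite type over $S$, over which $\cB$ is smooth and the universal curve is a family of nodal curves. Each member has degree one over a fibre of $\cB$ and has the same arithmetic genus. It is thus a copy of that fibre with rational trees attached, and its projection to $X$ is a stable map.

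Let $K$ be an algebraic closure of $k(S)$, and $R\subset K$ a henselization of $\O_{S,s}$. Let $\cM$ be the stack of Notation \ref{not:stable} for $\cB_R$. The curves over its closed fibre have only rational components. By Lemmas \ref{lem:roots}(1) and \ref{lem:spread}, the sheaf $\cT$ has a section over each generic point of $H_K$. As in the proof of Proposition \ref{prop:polygon}, there is then a finite cover $S'\to S$ by a smooth curve such that $\cT$ has a section over each generic point of the normal scheme $H'=H\times_SS'$.

Let $j$ be the inclusion of these generic points. By Lemma \ref{lem:roots}(2), the map $\cT\to j_*j^*\cT$ is bijective on stalks. Hence $\cT$ has a section over all of $H'$. A point of $S'(k)$ above $o$ lifts $\Gamma$ to an $L$-point of $H'$. As $L$ is perfect, we conclude that $\alpha$ vanishes on $\Gamma$, and therefore on the graph of $g$.
\end{proof}

\begin{theorem}\label{thm:mu}
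A class $\alpha\in H^2(X,\mu_p)$ which vanishes on every rational curve is zero.
\end{theorem}
\begin{proof}
Choose $E$ ordinary. By \eqref{eq:inject} and Proposition \ref{prop:criterion}, it suffices to show that $\gamma_g=0$ for every $g\colon B^\circ\times E\to X$ with $B$ of genus at least two.

Consider \eqref{eq:resolve}. By Notation \ref{not:brauer}, the class $\tilde g^*\alpha$ is the sum of $\sigma^*\beta$, for some $\beta\in H^2(B\times E,\mu_p)$, and the class of an exceptional divisor. In particular, $\gamma_g$ is the restriction of the image $\bar\beta$ of $\dlog\beta$ in $H^1(B\times E,\pr_1^*\Omega^1_B)$.

We now regard $\tilde g$ as a family of maps from $B$, parametrized by $E$. The map $\sigma$ is an isomorphism over the generic point of $E$. By Proposition \ref{prop:constant}, $\beta$ vanishes on $B_L$ for $L=k(E)_\perf$. Hence there is an iterated Frobenius $\Phi\colon E'\to E$ and a dense open $E''\subset E'$ such that $\beta'=(1\times\Phi)^*\beta$ vanishes on $B\times E''$.

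The Brauer class of $\beta'$ is then zero, so $\beta'=c_1(\cL)$ for a line bundle $\cL$ which is a $p$-th power on $B\times E''$. Up to a $p$-th power, $\cL$ comes from a divisor supported on $B\times(E'\setminus E'')$. Thus $\beta'$ is pulled back from $E'$, which gives $(1\times\Phi)^*\bar\beta=0$. Since $E$ is ordinary, $\Phi^*$ is injective on $H^*(E,\O)$. By the K\"unneth formula, $\bar\beta=0$.
\end{proof}

\section{Consequences}\label{sec:consequences}

Here we deduce the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:coherent}]
The kernel of $F$ on $H^2(X,\O_X)$ is a quotient of $H^1(X,B^1)$, so $F$ is injective by Theorem \ref{thm:alpha}. A finite-dimensional $k$-vector space with an injective $p$-linear endomorphism is spanned by its fixed vectors. By the Artin--Schreier sequence, the fixed vectors come from $H^2(X,\Z/p)$, which is zero by Theorem \ref{thm:etale}.
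\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
The composition factors of $G$ are copies of $\alpha_p$, $\Z/p$ and $\mu_p$. These are covered by Theorems \ref{thm:alpha}, \ref{thm:etale} and \ref{thm:mu}. Suppose that $0\to G'\to G\to G''\to0$ is exact and that the result holds for $G'$ and $G''$. A class in $H^2(X,G)$ which vanishes on all rational curves maps to zero in $H^2(X,G'')$, so it comes from $H^2(X,G')$. Any such lift again vanishes on all rational curves, because $H^1(\P^1,G'')=0$. It is therefore zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pic}]
We have $H^1(X,\O_X)=0$ by \cite{Gou}, and $H^2(X,\O_X)=0$. So every line bundle on $X$ lifts uniquely to every infinitesimal deformation. Lifting an ample line bundle and applying Grothendieck's existence theorem gives the first assertion.

For the second, let $R'$ be the normalization of $R$ in a finite extension $K'/K$. The scheme $\mathcal X_{R'}$ is regular, and its closed fibre is an integral principal divisor. Thus $\Pic(\mathcal X_{K'})=\Pic(\mathcal X_{R'})=\Pic(X)$. Now take the colimit over $K'$.
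\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:low}]
The groups $H^i(X,\O_X)$ vanish for $i=1,2,n$, which settles $n\le3$. Let $n=4$. The groups $H^i(X,\Z_p)$ are finitely generated over $\Z_p$ and embed in $H^i(X,W\O_X)$, so they are finite for $i>0$ by \cite{Esn}. Consider the exact sequences
\[ 0\to H^i(X,\Z_p)/p\to H^i(X,\Z/p)\to H^{i+1}(X,\Z_p)[p]\to0. \]
The middle term is the kernel of $F-1$ on $H^i(X,\O_X)$, so it vanishes for $i=1,2,4$ and for $i>4$. The case $i=2$ gives $H^3(X,\Z_p)=0$, and the case $i=4$ gives $H^4(X,\Z_p)=0$. Hence $H^3(X,\Z/p)=0$, and $F$ is nilpotent on $H^3(X,\O_X)$. If $X$ is Frobenius split or ordinary, $F$ is also injective on this group.
\end{proof}

\begin{remark}[Cycle classes]\label{rmk:milne}
Put $\Z/p^r(j)=W_r\Omega^j_{\log}[-j]$. The groups $H^i(X,\Z/p^r(j))$ are the $k$-points of perfect unipotent algebraic groups. Milne's duality \cite[\S1]{Mil} pairs the component group of $H^{2n-2}(X,\Z/p^r(n-1))$ perfectly with that of $H^2(X,\mu_{p^r})$. Theorem \ref{thm:flat} therefore implies that the classes of rational curves generate the former component group. We make no claim about the identity component, which has no $\ell$-adic counterpart.
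\end{remark}

\end{document}
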